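\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\usepackage[breaklinks=true]{hyperref}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\UA}{\mathfrak{A}}
\newcommand{\Ag}{\mathbf{A}_g}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\mc}{\mathscr}
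\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title[Powers of divisors on a very general abelian variety]{Periods, polynomial functions, and powers of divisors on a very general abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a very general complex abelian variety of dimension $g$, and let $1 \le k \le g$. We prove that every non-torsion class $D \in \Pic^0(A)$ satisfies $D^k \neq 0$ in the rational Chow ring as soon as $k \le \binom{g-k+1}{2}$, and in particular for $k \le g - \sqrt{2g}$. Voisin proved this for $k = 2$ and conjectured it for $k \le g/2$. We show that our bound is optimal for $k = 2$ and $k=3$. We also prove that $D^2 \neq 0$ for every non-torsion $D \in \Pic^0$ on the Jacobian of a very general curve of genus $g \ge 4$, which was known for $g = 4$. Both nonvanishing theorems come from one result: if some points of an abelian variety depend on enough moduli, then polynomial functions of low degree on the group they generate are invariants of rational equivalence.
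\end{abstract}

\maketitle

\tableofcontents

\setlength{\parskip}{0.2cm}

\section{Introduction}

\subsection{Powers of divisors} \label{intro-powers}

Let $A$ be a complex abelian variety of dimension $g$, and let $\CH(A)$ be its Chow ring with rational coefficients. A class $D \in \Pic^0(A)$ has powers $D^k \in \CH^k(A)$. They vanish if $D$ is torsion or if $k > g$. In the remaining cases it is hard to tell whether they vanish, because for $k \ge 2$ both the cohomology class and the Abel--Jacobi invariant of $D^k$ are zero.

The Fourier transform turns this into a question about zero-cycles. For a point $x$ of an abelian variety, the function $n \mapsto [nx]$ from $\BZ$ to $\CH_0$ is a polynomial of degree at most $g$, by a theorem of Bloch~\cite{bloch}. Its degree is less than $k$ exactly when the Pontryagin power $([x] - [0])^{*k}$ vanishes. When $x$ is the point of the dual variety given by $D$, this is equivalent to $D^k = 0$, see~\ref{fourier}.

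The set
\[
	V_k(A) := \{ x \in A : ([x] - [0])^{*k} = 0 \text{ in } \CH_0(A) \}
\]
was introduced by Voisin~\cite{v1} in her work on the gonality of curves in abelian varieties. It is a countable union of closed subvarieties, and it contains the torsion points. In this paper we ask when it contains nothing else. The difficulty is that \emph{every} point has to be treated, including the special points that are defined over an algebraic extension of the field of definition of $A$.

\subsection{Main results}

We prove two statements about very general members of families of abelian varieties.
\begin{enumerate}
	\item[\textbf{(1)}] Let $A$ be a very general abelian variety of dimension $g$, and let $1 \le k \le g$. If $k \le \binom{g-k+1}{2}$, then $D^k \neq 0$ for every non-torsion $D \in \Pic^0(A)$. More generally, if $mk \le \binom{g-k+1}{2}$, then $m$ linearly independent elements of $\Pic^0(A)$ satisfy no nonzero homogeneous polynomial relation of degree $k$ in $\CH(A)$. (Theorem~\ref{thm-general})
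	\item[\textbf{(2)}] If $A$ is the Jacobian of a very general curve, or of a very general trigonal curve, of genus $g \ge 4$, then $D^2 \neq 0$ for every non-torsion $D \in \Pic^0(A)$. If $A$ is a very general Prym variety of dimension $g \ge 5$, then $D^3 \neq 0$ for every such $D$. (Theorem~\ref{thm-jac})
\end{enumerate}
They are special cases of a result about a single abelian variety. To state it, write $t(A)$ for the least transcendence degree of a field of definition of $A$, and put $c_k := kg - \binom{k}{2}$.
\begin{enumerate}
	\item[\textbf{(3)}] Let $A$ have Mumford--Tate group $\mathrm{GSp}_{2g}$, let $1 \le k \le g$, and let $\Lambda \subset A(\BC)$ be a free subgroup of rank $m$. Assume that $t(A) \ge c_k + mk$. If $\sum_{\lambda \in \Lambda} n_\lambda [\lambda] = 0$ in $\CH_0(A)$, then $\sum_\lambda n_\lambda\, p(\lambda) = 0$ for every polynomial function $p$ on $\Lambda$ of degree at most $k$. (Theorem~\ref{thm-main})
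\end{enumerate}
The theorem that we prove has a weaker hypothesis, which also counts the moduli of the points of $\Lambda$.

\subsubsection{Discussion of \textbf{(1)}} \label{discuss-1}

The previous results are due to Voisin.
\begin{enumerate}[label=(\alph*)]
	\item One always has $\dim V_k(A) \le k-1$. If $A$ is very general and $g \ge 2k-1$, then $V_k(A)$ is countable. \cite[Thm.\ 0.8]{v1}
	\item If $A$ is very general and $g \ge 4$, then $V_2(A)$ is the set of torsion points. \cite[Thm.\ 1.2(i)]{v2}
\end{enumerate}
In~\cite[Rem.\ 1.5]{v2} she proposed the conjecture that, for $A$ very general and $g \ge 2k$, only torsion classes satisfy $D^k = 0$. Since $k \le \binom{k+1}{2}$, this conjecture follows from \textbf{(1)}. Our range is larger than the conjectured one for every $k \ge 3$. The table compares the smallest values of $g$.
\[
	\begin{array}{l|cccccccc}
		k & 2 & 3 & 4 & 5 & 6 & 7 & 10 & 55 \\ \hline
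		\text{conjectured in \cite{v2}} & 4 & 6 & 8 & 10 & 12 & 14 & 20 & 110 \\
		\text{proved here} & 4 & 5 & 7 & 8 & 9 & 11 & 14 & 65
	\end{array}
\]
Our bound holds for all $k \le g - \sqrt{2g}$. As $D^{g+1} = 0$, it is asymptotically optimal. It is exactly optimal for $k = 2$ and $k = 3$: we construct non-torsion classes with $D^2 = 0$ on a very general abelian threefold, and with $D^3 = 0$ on a very general abelian fourfold (Section~\ref{sec-sharp}). We do not know whether it is exactly optimal for $k \ge 4$.

We also sharpen (a). If $A$ is very general, then every subvariety contained in $V_k(A)$, other than a torsion point, has dimension at most $k - 1 - \binom{g-k+1}{2}$ (Corollary~\ref{cor-dim}).

\subsubsection{Discussion of \textbf{(2)}} \label{discuss-2}

Voisin proved the statement about Jacobians for $g = 4$ \cite[Thm.\ 1.2(ii)]{v2}, and she expected it to hold for all $g \ge 4$ \cite[Rem.\ 1.4]{v2}. The particular case of the difference of the two trigonal pencils in genus $4$ is due to Verni~\cite{verni}. By~\cite[Lem.\ 1.1]{v2}, the statement may be rephrased as the nonvanishing of $D^2$ on the symmetric square of the curve.

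For $k = 2$ and $m = 1$, the hypothesis of \textbf{(3)} reads $t(A) \ge 2g+1$. This cannot be lowered to $2g$ for any $g \ge 3$, see~\ref{ex-trigonal}. It may be compared with the theorem of Colombo, Naranjo and Pirola~\cite{cnp} that, away from the non-simple ones, the abelian varieties with $\dim V_2(A) > 0$ depend on at most $2g-1$ moduli. Our method says nothing about $D^3$ on a very general Jacobian of large genus, because $3g-3 < c_3 + 3$.

\subsubsection{Discussion of \textbf{(3)}} \label{discuss-3}

The proof of (b) in~\cite{v2} starts from an algebraic analysis of the equation $(\delta D)^2 = 0$, where $\delta D$ is the infinitesimal invariant of $D$. It ends with an argument of Baldi which uses the Ax--Schanuel theorem of~\cite{bcfn}. We also use an Ax--Schanuel theorem, but we use it first, and this makes the algebraic analysis unnecessary.

Write $A = \BC^g/(\BZ^g + \tau \BZ^g)$, and let $A$ and its points move. We only allow motions which keep the first $k$ rows of $\tau$ constant. This imposes $c_k$ conditions. Along such a motion, the first $k$ coordinate $1$-forms of $\BC^g$ have constant periods, so they define holomorphic forms on the total space of the family. Mumford's argument~\cite{mumford} applies to their wedge products. It gives \textbf{(3)}, provided that the first $k$ coordinates of the logarithms of the points still vary independently. Gao's mixed Ax--Schanuel theorem~\cite{gao-as} shows that they do.

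Both steps have precedents. Wedge products of $1$-forms which lift to the total space of a family are used to detect cycles by Collino and Pirola~\cite{cp} and by Voisin~\cite{v3}. Our rank computation, Proposition~\ref{prop-rank}, is a holomorphic analogue of the computations of the generic rank of the Betti map by Andr\'e, Corvaja and Zannier~\cite{acz} and by Gao~\cite[Sect.\ 9]{gao-as}, and its proof follows the same pattern as Gao's.

\subsection{Overview of the paper}

In Section~\ref{sec-cycles}, we relate polynomial functions to Pontryagin products and to products of divisors~(\ref{ssec-poly}), and we prove the form of Mumford's theorem that we need~(\ref{ssec-mumford}).

Section~\ref{sec-univ} is expository. It recalls the uniformization of the universal abelian variety and states the Ax--Schanuel theorem.

In Section~\ref{sec-rank}, we prove that the periods and logarithms described in~\ref{discuss-3} have independent differentials.

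In Section~\ref{sec-main}, we prove \textbf{(3)} in~\ref{ssec-main}, and we deduce \textbf{(1)} and \textbf{(2)} in~\ref{ssec-apps}.

In Section~\ref{sec-sharp}, we construct non-torsion points of $V_2$ and $V_3$ just outside the range of the theorems.

\subsection{Notations}

\subsubsection{General notations}

Varieties are irreducible and defined over $\BC$ unless we say otherwise. Chow groups have rational coefficients. A \emph{very general} point of a variety is a point outside a suitable countable union of proper closed subvarieties. A very general abelian variety is a very general point of the moduli space of abelian varieties with a polarization of some fixed type.

Linear independence of points of an abelian variety is over $\BZ$. An abelian variety is \emph{Hodge generic} if its Mumford--Tate group is $\mathrm{GSp}_{2g}$. In that case it is simple and its endomorphism ring is $\BZ$.

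\subsubsection{Specialized notations}

Throughout, $k$ is an integer with $1 \le k \le g$, and
\[
	c_k := kg - \binom{k}{2} = \binom{g+1}{2} - \binom{g-k+1}{2}.
\]
This is the number of independent entries in the first $k$ rows of a symmetric $g \times g$ matrix. The spaces $\UA^m$ and $\mc{X}^m$ and the map $\uu$ are defined in~\ref{unif}, and the numbers $t(A; y_1, \ldots, y_r)$ in~\ref{moduli-count}.

\section{Relations among zero-cycles} \label{sec-cycles}

\subsection{Polynomial functions} \label{ssec-poly}

\subsubsection{} \label{lem-moments}

Let $\Lambda$ be a free abelian group with basis $x_1, \ldots, x_m$, and write its elements as $\lambda = \sum_i \lambda_i x_i$. Let $e^\lambda$ denote the corresponding element of the group ring $\BQ[\Lambda]$, and let $I$ be the augmentation ideal. A \emph{polynomial function} on $\Lambda$ is a polynomial in $\lambda_1, \ldots, \lambda_m$ with rational coefficients.

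\begin{lem}
	An element $\sum n_\lambda e^\lambda$ lies in $I^{k+1}$ if and only if $\sum n_\lambda\, p(\lambda) = 0$ for every polynomial function $p$ of degree at most $k$.
\end{lem}
\begin{proof}
	The ring $\BQ[\Lambda]/I^{k+1}$ is a truncated polynomial ring on the elements $e^{x_i} - 1$. Hence $e^\lambda \mapsto \exp(\sum_i \lambda_i T_i)$ defines an isomorphism
	\[
		\BQ[\Lambda]/I^{k+1} \simeq \BQ[T_1, \ldots, T_m]/(T_1, \ldots, T_m)^{k+1}.
	\]
	The coefficient of $\prod_i T_i^{d_i}$ in the image of $\sum n_\lambda e^\lambda$ is $\sum n_\lambda \prod_i \lambda_i^{d_i}/d_i!$.
\end{proof}

\subsubsection{The Fourier transform} \label{fourier}

Let $A$ be an abelian variety with dual $\wh{A}$. A point $x \in A$ defines a class $D_x \in \Pic^0(\wh{A})$. By Beauville~\cite{beau-fourier}, the Fourier transform restricts to an injective ring homomorphism
\[
	\mc{F} : (\CH_0(A), *) \to (\CH(\wh{A}), \cdot\,), \qquad \mc{F}([x]) = \exp(D_x),
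\]
where $*$ is the Pontryagin product. Put
\[
	\gamma(x) := \sum_{n=1}^g \frac{(-1)^{n-1}}{n} ([x] - [0])^{*n},
\]
so that $\mc{F}(\gamma(x)) = D_x$. It follows that $\gamma(x)$ is nilpotent and additive in $x$, that it vanishes when $x$ is torsion, and that $[x] = \exp(\gamma(x))$. Moreover, the three conditions
\[
	([x] - [0])^{*k} = 0, \qquad \gamma(x)^{*k} = 0, \qquad D_x^k = 0
\]
are equivalent.

\subsubsection{} \label{lem-divisors}

Now let $x_1, \ldots, x_m \in A$ be linearly independent, and let $\Lambda$ be the group that they generate. There is a ring homomorphism $\BQ[\Lambda] \to \CH_0(A)$ given by $e^\lambda \mapsto [\lambda]$. A bound on its kernel excludes relations among divisors.

\begin{lem}
	Assume that the kernel of $\BQ[\Lambda] \to \CH_0(A)$ is contained in $I^{k+1}$. Then $P(D_{x_1}, \ldots, D_{x_m}) \neq 0$ for every nonzero homogeneous $P \in \BQ[T_1, \ldots, T_m]$ of degree $k$.
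\end{lem}
\begin{proof}
	Let $\gamma_i \in \BQ[\Lambda]$ be defined by the formula for $\gamma(x_i)$, with $e^{x_i} - 1$ in place of $[x_i] - [0]$. Under the isomorphism in the proof of Lemma~\ref{lem-moments}, the element $P(\gamma_1, \ldots, \gamma_m)$ maps to $P$. So it is not in $I^{k+1}$, and its image in $\CH_0(A)$ is nonzero. The Fourier transform of this image is $P(D_{x_1}, \ldots, D_{x_m})$.
\end{proof}

\subsection{Holomorphic forms on the total space} \label{ssec-mumford}

We need Mumford's theorem for forms that exist only over an analytic submanifold of the base of a family. In this setting it is a direct consequence of the residue theorem.

\subsubsection{} \label{def-trivial}

Let $\mc{A} \to S$ be an abelian scheme over a smooth variety.

\begin{defn}
	A formal integral combination $\sum_\lambda n_\lambda s_\lambda$ of sections of $\mc{A}$ is \emph{rationally trivial over $S$} if there exist finitely many smooth projective families of curves $\mc{C}_\alpha \to S$, morphisms $h_\alpha : \mc{C}_\alpha \to \mc{A}$ over $S$, and rational functions $\varphi_\alpha$ on $\mc{C}_\alpha$, such that:
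	\begin{itemize}
		\item $\operatorname{div} \varphi_\alpha = \sum_\beta a_{\alpha\beta}\, \sigma_{\alpha\beta}(S)$ for disjoint sections $\sigma_{\alpha\beta}$ of $\mc{C}_\alpha \to S$;
		\item $\sum_{\alpha, \beta} a_{\alpha\beta}\, (h_\alpha \circ \sigma_{\alpha\beta}) = \sum_\lambda n_\lambda s_\lambda$ as formal combinations of sections.
	\end{itemize}
\end{defn}

\subsubsection{} \label{lem-mumford}

For a holomorphic map $T \to S$ from a complex manifold, let $\mc{A}_T$ be the total space of the pulled back family.

\begin{lem}
	Assume that $\sum n_\lambda s_\lambda$ is rationally trivial over $S$. Then $\sum n_\lambda\, s_\lambda^* \Omega = 0$ on $T$ for every holomorphic $j$-form $\Omega$ on $\mc{A}_T$ with $j \ge 1$.
\end{lem}
\begin{proof}
	A $j$-form vanishes if it vanishes on every $j$-dimensional submanifold. So we may assume that $T$ is a polydisc with coordinates $t_1, \ldots, t_j$. Put $dt := dt_1 \wedge \cdots \wedge dt_j$. It suffices to treat one family of curves at a time, and we drop the index $\alpha$.

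	The meromorphic form $(d\varphi/\varphi) \wedge h^*\Omega$ has top degree on the $(j+1)$-dimensional manifold $\mc{C}_T$. It therefore equals $\eta \wedge dt$ for a unique relative meromorphic $1$-form $\eta$, which is holomorphic away from the sections $\sigma_\beta$. Near a point of $\sigma_\beta(T)$, choose coordinates $(w, t)$ in which this section is $w = 0$, and write
	\[
		h^*\Omega = b(w, t)\, dt + dw \wedge (\cdots).
	\]
	The difference $d\varphi/\varphi - a_\beta\, dw/w$ is holomorphic. So, on the fiber over $t$, the residue of $\eta$ at $\sigma_\beta(t)$ is $a_\beta\, b(0, t)$. On the other hand, $\sigma_\beta^* h^* \Omega = b(0, t)\, dt$. The residue theorem on each fiber now gives $\sum_\beta a_\beta\, \sigma_\beta^* h^* \Omega = 0$.
\end{proof}

\section{Interlude: The universal abelian variety} \label{sec-univ}

\subsection{Uniformization and moduli}

\subsubsection{} \label{unif}

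Let $\Ag$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $3$ structure. Let $\UA^m$ be the $m$-th fiber power of the universal abelian variety over $\Ag$, so that $\UA^0 = \Ag$. These are smooth varieties defined over $\Qbar$. We write a point of $\UA^m$ as $(A; x_1, \ldots, x_m)$. An integral $r \times m$ matrix $M$ defines a proper morphism $M : \UA^m \to \UA^r$. For $r = 0$ this is the projection to $\Ag$.

Let $\mathfrak{H}_g$ be the Siegel upper half space, and put $\mc{X}^m := \mathfrak{H}_g \times (\BC^g)^m$. There is a covering map
\[
	\uu : \mc{X}^m \to \UA^m
\]
which sends $(\tau; z_1, \ldots, z_m)$ to $\BC^g/(\BZ^g + \tau\BZ^g)$ together with the classes of the vectors $z_i$. The space $\mc{X}^m$ is an open subset of the vector space $\Sym^2 \BC^g \times (\BC^g)^m$. Zariski closures of subsets of $\mc{X}^m$ are taken in this vector space.

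\subsubsection{Counting moduli} \label{moduli-count}

Let $A$ be an abelian variety and let $y_1, \ldots, y_r \in A$. Define
\[
	t(A; y_1, \ldots, y_r)
\]
to be the least transcendence degree over $\BQ$ of an algebraically closed subfield of $\BC$ over which $A$ and the $y_i$ can be defined. We use the following properties.
\begin{enumerate}[label=(\roman*)]
	\item The number is unchanged when $A$ and the $y_i$ are replaced by their images under an isogeny. Indeed, if $A$ is defined over an algebraically closed field, then so are its finite subgroups and the division points of its rational points.
	\item If $A$ is principally polarized, the number is the dimension of the smallest closed subvariety of $\UA^r$ that is defined over $\Qbar$ and contains $(A; y_1, \ldots, y_r)$. Indeed, polarizations and level structures descend to any algebraically closed field of definition.
	\item A very general point $A$ of a $d$-dimensional subvariety of a moduli space of polarized abelian varieties has $t(A) \ge d$. Similarly, a very general point $x$ of a $d$-dimensional subvariety of a fixed $A$ has $t(A; x) \ge t(A) + d$. In both cases, the points that violate the inequality lie in countably many subvarieties of dimension less than $d$.
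\end{enumerate}

\subsection{The Ax--Schanuel theorem}

\subsubsection{Bi-algebraic subvarieties} \label{lem-bialg}

A closed subvariety $Y \subset \UA^m$ is \emph{bi-algebraic} if the analytic components of $\uu^{-1}(Y)$ have the same dimension as their Zariski closures. These are exactly the weakly special subvarieties \cite[Cor.\ 8.3]{gao-ao}, and they have the following description \cite[Prop.\ 1.1]{gao-apz}.\footnote{The reference treats $m = 1$. For general $m$, apply it in dimension $gm$, using the finite map $(A; x_1, \ldots, x_m) \mapsto (A^m; (x_1, \ldots, x_m))$.} The image $Y_0$ of $Y$ in $\Ag$ is weakly special. After a finite cover of $Y_0$, the variety $Y$ is the translate of an abelian subscheme by a torsion section and by a constant section of the isotrivial part. We need only the following consequence.

\begin{lem}
	Let $Y \subset \UA^m$ be bi-algebraic. Assume that it contains a point $(A; x_1, \ldots, x_m)$ with $A$ Hodge generic and the $x_i$ linearly independent. Then one of the following holds:
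	\begin{enumerate}[label=(\roman*)]
		\item $Y = \UA^m$.
		\item $Y$ is a connected component of a fiber of $M : A^m \to A^r$, for some integral $r \times m$ matrix $M$ of rank $r$, with $0 \le r \le m$.
	\end{enumerate}
\end{lem}
\begin{proof}
	The adjoint group of $\mathrm{GSp}_{2g}$ is simple. Hence a weakly special subvariety of $\Ag$ through a Hodge generic point is either that point or all of $\Ag$ \cite[Thm.\ 4.3]{moonen}. Also, since $\operatorname{End}(A) = \BZ$, every abelian subvariety of $A^m$ is the identity component of the kernel of an integral matrix.

	If $Y_0$ is a point, then $Y$ is a coset of an abelian subvariety of $A^m$, which gives (ii). If $Y_0 = \Ag$, then there is no isotrivial part, so the fiber of $Y$ over $A$ is a finite union of torsion cosets. A proper torsion coset cannot contain $(x_1, \ldots, x_m)$, because the $x_i$ are independent. This gives (i).
\end{proof}

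\subsubsection{} \label{thm-as}

The next theorem is due to Gao. It extends the theorems of Ax~\cite{ax} for a fixed abelian variety and of Mok, Pila and Tsimerman~\cite{mpt} for $\Ag$.

\begin{thm}
	Let $L \subset \mc{X}^m$ be a connected locally closed complex submanifold, and let $Y$ be the smallest bi-algebraic subvariety of $\UA^m$ containing $\uu(L)$. Then
	\[
		\dim Y \le \dim L^{\Zar} + \dim \uu(L)^{\Zar} - \dim L.
	\]
\end{thm}

This follows from~\cite[Thm.\ 1.1]{gao-as}, which is proved there for all mixed Shimura varieties of Kuga type, and in particular for $\UA^m$. To get the form above, intersect the graph of $\uu$ with $L^{\Zar} \times \uu(L)^{\Zar}$, and apply that theorem to an analytic component which contains the graph of $\uu|_L$.

\section{Independence of periods and logarithms} \label{sec-rank}

\subsection{The first $k$ rows} \label{ssec-rows}

Write $\tau_{ab}$ for the entries of $\tau \in \mathfrak{H}_g$, and $z_{ia}$ for the $a$-th coordinate of $z_i \in \BC^g$. Let
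\[
	\Phi : \mc{X}^m \to \BC^{c_k} \times \BC^{mk}
\]
be the map whose coordinates are the $\tau_{ab}$ with $a \le k$ and $a \le b$, followed by the $z_{ia}$ with $a \le k$. It is the restriction of a surjective linear map.

\subsubsection{} \label{prop-rank}

The restriction of $\Phi$ to a subvariety cannot be a submersion if some projection of the subvariety is too small. In the Hodge generic case there is no other obstruction.

\begin{prop}
	Let $B \subset \UA^m$ be a closed subvariety, with smooth locus $B^{\mathrm{sm}}$. Assume the following:
	\begin{enumerate}[label=(\roman*)]
		\item $B$ contains a point $(A; x_1, \ldots, x_m)$ with $A$ Hodge generic and the $x_i$ linearly independent.
		\item For $0 \le r \le m$ and every integral $r \times m$ matrix $M$ of rank $r$, we have $\dim M(B) \ge c_k + rk$.
	\end{enumerate}
	Then the restriction of $\Phi$ to $\uu^{-1}(B^{\mathrm{sm}})$ is a submersion on a dense open subset.
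\end{prop}
\begin{proof}
	Put $e := \dim B - c_k - mk$. By (ii) for the identity matrix, $e \ge 0$. If the proposition fails, there is a nonempty open subset $U \subset \uu^{-1}(B^{\mathrm{sm}})$ on which $\Phi$ has constant rank less than $c_k + mk$. The fibers of $\Phi|_U$ are then manifolds of dimension greater than $e$.

	Choose $\wt{b} \in U$ whose image $b = (A'; x'_1, \ldots, x'_m)$ satisfies the following conditions:
	\begin{itemize}
		\item $A'$ is Hodge generic, and the $x'_i$ are linearly independent.
		\item For every $M$ as in (ii), the fiber of $M|_B$ through $b$ has dimension $\dim B - \dim M(B)$ at $b$.
	\end{itemize}
	This is possible because the conditions exclude only countably many closed subvarieties of $B$. These subvarieties are proper, by (i) in the case of the first condition.

	Let $L$ be the connected component through $\wt{b}$ of the fiber of $\Phi|_U$, so that $\dim L > e \ge 0$. Let $Y$ be the smallest bi-algebraic subvariety containing $\uu(L)$. We will show that $\dim L \le e$ in both cases of Lemma~\ref{lem-bialg}, which is a contradiction.

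	Suppose first that $Y = \UA^m$. The set $L$ lies in an affine subspace of codimension $c_k + mk$, and $\uu(L) \subset B$. Theorem~\ref{thm-as} gives
	\[
		\dim \UA^m \le (\dim \UA^m - c_k - mk) + \dim B - \dim L,
	\]
	that is, $\dim L \le e$.

	Suppose next that $Y$ is a component of a fiber of $M : (A')^m \to (A')^r$, so that $\dim Y = (m-r)g$. Since $L$ is connected, $\tau$ is constant on $L$, and $(z_1, \ldots, z_m)$ stays in a translate of $\ker(M) \otimes \BC^g$. On this translate $\Phi$ has rank $(m-r)k$. As $\Phi$ is constant on $L$, we obtain
	\[
		\dim L^{\Zar} \le (m-r)(g-k).
	\]
	The variety $\uu(L)^{\Zar}$ is irreducible, passes through $b$, and lies in a fiber of $M|_B$. By the choice of $b$ and by (ii),
	\[
		\dim \uu(L)^{\Zar} \le \dim B - \dim M(B) \le \dim B - c_k - rk.
	\]
	Now Theorem~\ref{thm-as} gives
	\[
		(m-r)g \le (m-r)(g-k) + \dim B - c_k - rk - \dim L,
	\]
	and again $\dim L \le e$.
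\end{proof}

\subsection{Forms with constant periods}

\subsubsection{} \label{lem-forms}

Let $T \subset \mc{X}^m$ be a locally closed complex submanifold, and let $\mc{A}_T$ be the pullback of the universal abelian variety to $T$. An element $\lambda \in \BZ^m$ defines a section $s_\lambda$ of $\mc{A}_T$, namely the class of $\sum_i \lambda_i z_i$.

\begin{lem}
	Assume that the first $k$ rows of $\tau$ are constant on $T$. For each $1 \le j \le k$, there is a holomorphic $j$-form $\Omega_j$ on $\mc{A}_T$ such that, for all $\lambda \in \BZ^m$,
	\[
		s_\lambda^* \Omega_j = \sum_{1 \le i_1, \ldots, i_j \le m} \lambda_{i_1} \cdots \lambda_{i_j}\; dz_{i_1 1} \wedge dz_{i_2 2} \wedge \cdots \wedge dz_{i_j j}.
	\]
\end{lem}
\begin{proof}
	The manifold $\mc{A}_T$ is the quotient of $T \times \BC^g$ by $\BZ^g \times \BZ^g$, where $(n, n')$ acts on the second factor by $\zeta \mapsto \zeta + n + \tau n'$. For $a \le k$, the $a$-th coordinate of $n + \tau n'$ is constant on $T$. So the $1$-form $d\zeta_a$ on $T \times \BC^g$ is invariant, and it descends to $\mc{A}_T$. It satisfies $s_\lambda^*\, d\zeta_a = \sum_i \lambda_i\, dz_{ia}$. Take $\Omega_j := d\zeta_1 \wedge \cdots \wedge d\zeta_j$.
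\end{proof}

\section{Nonvanishing in the Chow ring} \label{sec-main}

\subsection{Polynomial functions as invariants of rational equivalence} \label{ssec-main}

\subsubsection{} \label{thm-main}

Here is the general form of \textbf{(3)}.

\begin{thm}
	Let $A$ be a Hodge generic abelian variety of dimension $g$, and let $1 \le k \le g$. Let $x_1, \ldots, x_m \in A$ be linearly independent, and let $\Lambda$ be the group that they generate. Assume:
	\begin{itemize}
		\item[\emph{($\star$)}] For $0 \le r \le m$ and all linearly independent $y_1, \ldots, y_r \in \Lambda$, we have
		\[
			t(A; y_1, \ldots, y_r) \ge c_k + rk.
		\]
	\end{itemize}
	Then the kernel of $\BQ[\Lambda] \to \CH_0(A)$ is contained in $I^{k+1}$. In other words, if $\sum n_\lambda [\lambda] = 0$, then $\sum n_\lambda\, p(\lambda) = 0$ for every polynomial function $p$ of degree at most $k$.
\end{thm}

Note that ($\star$) holds for every $\Lambda$ of rank $m$ if $t(A) \ge c_k + mk$.

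\begin{proof}
	An isogeny is injective on $\Lambda$, preserves the hypotheses, and sends a rational equivalence to a rational equivalence. So we may assume that $A$ is principally polarized, and we choose a level structure.

	Let $B \subset \UA^m$ be the smallest closed subvariety defined over $\Qbar$ that contains $(A; x_1, \ldots, x_m)$. For an integral $r \times m$ matrix $M$ of rank $r$, the variety $M(B)$ is the $\Qbar$-Zariski closure of a point $(A; y_1, \ldots, y_r)$ with the $y_i \in \Lambda$ independent. By ($\star$) and~\ref{moduli-count}(ii), the variety $B$ satisfies the hypotheses of Proposition~\ref{prop-rank}.

	Suppose that $\sum n_\lambda [\lambda] = 0$ in $\CH_0(A)$. After multiplying by a positive integer, we may assume that the $n_\lambda$ are integers and that
	\[
		\sum_\lambda n_\lambda [\lambda] = \sum_\alpha (h_\alpha)_* \operatorname{div} \varphi_\alpha
	\]
	as zero-cycles, for finitely many smooth projective curves $C_\alpha$, morphisms $h_\alpha : C_\alpha \to A$, and rational functions $\varphi_\alpha$. Choose a subfield $K \subset \BC$, finitely generated over $\Qbar$, over which all of these data are defined. We include among the data the polarization, the level structure, the $x_i$, and every zero and pole of the $\varphi_\alpha$.

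	Spread the data out over a smooth $\Qbar$-variety with function field $K$, and let $S$ be its base change to $\BC$. After shrinking $S$, we have an abelian scheme $\mc{A} \to S$ with sections $s_\lambda$ such that $\sum n_\lambda s_\lambda$ is rationally trivial over $S$. The classifying map $S \to \UA^m$ dominates $B$. After shrinking again, it is a smooth morphism onto a dense open subset $B^\circ \subset B^{\mathrm{sm}}$.

	By Proposition~\ref{prop-rank}, there is a point $\wt{b} \in \uu^{-1}(B^\circ)$ at which the restriction of $\Phi$ to $\uu^{-1}(B^\circ)$ is a submersion. Consider the locus in $\uu^{-1}(B^\circ)$ where the first $k$ rows of $\tau$ have the same value as at $\wt{b}$, and let $T$ be a small neighborhood of $\wt{b}$ in this locus. Then $T$ is a manifold, and the $mk$ forms
	\[
		dz_{ia} \qquad (1 \le i \le m,\ 1 \le a \le k)
	\]
	are linearly independent at each point of $T$. Since $S \to B^\circ$ is smooth and $T$ is small, the map $T \to B^\circ$ lifts to a holomorphic map $T \to S$. The pullbacks of $\mc{A}$ and of the $s_\lambda$ along this lift are the family and the sections considered in~\ref{lem-forms}.

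	Apply Lemma~\ref{lem-mumford} to the forms $\Omega_j$ of Lemma~\ref{lem-forms}. For $1 \le j \le k$, we obtain
	\[
		\sum_{i_1, \ldots, i_j} \Big( \sum_\lambda n_\lambda\, \lambda_{i_1} \cdots \lambda_{i_j} \Big)\, dz_{i_1 1} \wedge \cdots \wedge dz_{i_j j} = 0 \quad \text{on } T.
	\]
	The $m^j$ wedge products in this sum are linearly independent, so each coefficient vanishes. Also $\sum n_\lambda = 0$, because the cycle has degree zero. Thus $\sum n_\lambda\, p(\lambda) = 0$ for every monomial $p$ of degree at most $k$, and we conclude by Lemma~\ref{lem-moments}.
\end{proof}

\subsubsection{} \label{cor-single}

Combining this with the Fourier transform gives a statement about divisors which involves only $A$.

\begin{cor}
	Let $A$ be Hodge generic, with $t(A) \ge c_k + mk$, and let $D_1, \ldots, D_m \in \Pic^0(A)$ be linearly independent. Then $P(D_1, \ldots, D_m) \neq 0$ in $\CH^k(A)$ for every nonzero homogeneous $P \in \BQ[T_1, \ldots, T_m]$ of degree $k$.
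\end{cor}
\begin{proof}
	The dual variety $\wh{A}$ is isogenous to $A$, so it satisfies the same hypotheses. Apply Theorem~\ref{thm-main} and Lemma~\ref{lem-divisors} to the points $D_1, \ldots, D_m$ of $\wh{A}$.
\end{proof}

\subsection{Very general members of families} \label{ssec-apps}

\subsubsection{} \label{thm-general}

We first treat the whole moduli space. The following theorem contains \textbf{(1)}.

\begin{thm}
	Let $A$ be a very general abelian variety of dimension $g$, and let $1 \le k \le g$.
	\begin{enumerate}[label=(\roman*)]
		\item If $k \le \binom{g-k+1}{2}$, then $D^k \neq 0$ for every non-torsion $D \in \Pic^0(A)$, and $V_k(A)$ is the set of torsion points. This applies when $g \ge 2k$, and when $k \le g - \sqrt{2g}$.
		\item If $mk \le \binom{g-k+1}{2}$, then the multiplication map $\Sym^k E \to \CH^k(A)$ is injective for every $m$-dimensional subspace $E \subset \Pic^0(A) \otimes \BQ$.
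		\item If $g \ge (1 + \sqrt{2})k$, then $D_1 \cdots D_k \neq 0$ for all non-torsion $D_1, \ldots, D_k \in \Pic^0(A)$.
	\end{enumerate}
\end{thm}
\begin{proof}
	The variety $A$ is Hodge generic, and
	\[
		t(A) = \binom{g+1}{2} = c_k + \binom{g-k+1}{2}.
	\]
	So (ii) follows from Corollary~\ref{cor-single}. Part (i) is the case $m = 1$, applied to $A$ and to $\wh{A}$, together with~\ref{fourier}. For the last sentence of (i), note that $\binom{g-k+1}{2} \ge k$ if $g - k \ge k$, and that $\binom{g-k+1}{2} \ge g$ if $g - k \ge \sqrt{2g}$.

	In (iii), we have $\binom{g-k+1}{2} \ge k^2$, and the $D_i$ span a space $E$ of dimension at most $k$. Their product is nonzero in $\Sym^k E$, so (ii) applies.
\end{proof}

\subsubsection{} \label{cor-dim}

Outside the range of part (i), the moduli of the point itself still give a bound.

\begin{cor}
	Let $A$ be Hodge generic with $t(A) \ge c_k$. Let $Z \subset A$ be a closed subvariety which is contained in $V_k(A)$ and is not a torsion point. Then
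	\[
		\dim Z \le c_k + k - 1 - t(A).
	\]
	In particular, if $A$ is very general, then $\dim Z \le k - 1 - \binom{g-k+1}{2}$.
\end{cor}
\begin{proof}
	A very general $x \in Z$ is non-torsion and satisfies $t(A; x) \ge t(A) + \dim Z$, by~\ref{moduli-count}(iii). We have $t(A; nx) = t(A; x)$ for $n \neq 0$. So, if the bound fails, then ($\star$) holds for $\Lambda = \BZ x$. But $(e^x - 1)^k$ maps to zero in $\CH_0(A)$ and does not lie in $I^{k+1}$. This contradicts Theorem~\ref{thm-main}.
\end{proof}

\subsubsection{} \label{thm-jac}

Finally, we turn to Jacobians and Prym varieties. The following theorem contains \textbf{(2)}.

\begin{thm}
	Let $D, D' \in \Pic^0(A)$ be non-torsion.
	\begin{enumerate}[label=(\roman*)]
		\item If $A$ is the Jacobian of a very general curve, or of a very general trigonal curve, of genus $g \ge 4$, then $D^2 \neq 0$.
		\item If $A$ is the Jacobian of a very general curve of genus $g \ge 6$, then $D \cdot D' \neq 0$.
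		\item If $A$ is the Prym variety of a very general \'etale double cover of a curve of genus $g + 1 \ge 6$, then $D^3 \neq 0$.
	\end{enumerate}
\end{thm}
\begin{proof}
	A very general point of a subvariety of the moduli space is Hodge generic as soon as one point of its closure is. A very general hyperelliptic Jacobian is Hodge generic, because the monodromy of the hyperelliptic family has finite index in $\mathrm{Sp}_{2g}(\BZ)$ \cite{acampo}. The closures of the Jacobian, trigonal and Prym loci all contain the hyperelliptic Jacobians, so $A$ is Hodge generic in every case. These three loci have dimensions $3g-3$, $2g+1$ and $3g$, in the stated ranges of $g$. For the facts about Prym varieties, see~\cite{beau-prym}.

	We have $c_2 = 2g-1$ and $c_3 = 3g-3$. Corollary~\ref{cor-single} therefore requires $t(A) \ge 2g+1$ for (i), $t(A) \ge 2g+3$ for (ii), and $t(A) \ge 3g$ for (iii). These inequalities hold by~\ref{moduli-count}(iii).
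\end{proof}

\section{Optimality for squares and cubes} \label{sec-sharp}

Theorem~\ref{thm-general}(i) requires $g \ge 4$ when $k = 2$, and $g \ge 5$ when $k = 3$. We show that its conclusion fails for all smaller $g$. An isogeny $A \to A'$ maps $V_k(A)$ into $V_k(A')$ and preserves non-torsion points, so it suffices to treat principal polarizations. For $g < k$ there is nothing to prove.

\subsection{Squares}

\subsubsection{Hyperelliptic curves}

The following example is well known, see~\cite[Rem.\ 1.4]{v2}. Let $C$ be hyperelliptic with a Weierstrass point $w$, and let $x = p - w$ for a very general $p \in C$. The hyperelliptic pencil gives $[x] + [-x] = 2[0]$ in the Chow group of the Jacobian, so $x$ is a non-torsion point of $V_2$. This covers $g = 2$.

\subsubsection{} \label{ex-trigonal}

Let $g \ge 3$. The curves of genus $g$ with a point $p$ such that $h^0(3p) \ge 2$ form an irreducible family of dimension $2g$, which contains the hyperelliptic curves~\cite{arbarello}. For $g = 3$ it is the family of all curves.

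\begin{prop}
	Let $A$ be the Jacobian of a very general curve in this family. Then $A$ is Hodge generic, $t(A) = 2g$, and $V_2(A)$ contains a non-torsion point.
\end{prop}
\begin{proof}
	The first two assertions follow as in~\ref{thm-jac}, since the family is defined over $\Qbar$. The curve $C$ is not hyperelliptic, so $|3p|$ defines a map $C \to \BP^1$ of degree $3$. By the Riemann--Hurwitz formula, it has a ramification point $q \neq p$. Thus $3p \sim 2q + r$ for some point $r$. Put $x := p - q \in A$, so that $r - q = 3x$. Pushing the linear equivalence forward along $z \mapsto z - q$ gives
	\[
		0 = [3x] - 3[x] + 2[0] = ([x] - [0])^{*2} * ([x] + 2[0]).
	\]
	The last factor equals $3[0]$ plus a nilpotent element, so it is invertible. Hence $x \in V_2(A)$.

	If $x$ were torsion, then $C$ would have a map to $\BP^1$ that is totally ramified over $0$ and $\infty$. Such a map has at most $2g$ other branch points. After rescaling $\BP^1$, we see that the curves with such a map form countably many families of dimension at most $2g-1$. Our curve lies in none of them.
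\end{proof}

For $g = 3$, this shows that Theorem~\ref{thm-general}(i) fails for $k = 2$, and hence for $k = 3$. For every $g \ge 3$, it shows that the hypothesis $t(A) \ge 2g+1$ in the case $(k, m) = (2, 1)$ of Corollary~\ref{cor-single} cannot be weakened.

\subsection{Cubes}

\subsubsection{} \label{ex-prym}

It remains to treat $(k, g) = (3, 4)$. The relation will come from a curve that is symmetric about the origin, so that the even powers cancel.

\begin{prop}
	Let $A$ be a very general abelian fourfold. Then $V_3(A)$ contains a non-torsion point.
\end{prop}
\begin{proof}
	The Prym map from the $12$-dimensional space of \'etale double covers of genus $5$ curves to the $10$-dimensional space of principally polarized fourfolds is dominant~\cite{beau-prym}. So $A$ is the Prym variety of a family of covers $\wt{C}_t \to C_t$, with involutions $\iota$, parameterized by a surface $T$ in which each isomorphism class occurs finitely often. The $C_t$ are not hyperelliptic, since hyperelliptic curves of genus $5$ have only $9$ moduli.

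	After a quasi-finite base change, we may identify the family of Prym varieties with $A \times T$. We may also choose a family of points $\epsilon_t$ of order two in the non-identity component of the kernel of the norm map. The Abel--Prym map
	\[
		\alpha_t : \wt{C}_t \to A, \qquad p \mapsto p - \iota p + \epsilon_t
	\]
	is an embedding \cite[Sect.\ 12.5]{bl}, and $\alpha_t \circ \iota = -\alpha_t$. Its image $X_t$ therefore determines the cover, so each curve $X_t$ occurs for only finitely many $t$. Let $Z \subset A^2$ be the closure of $\bigcup_t X_t \times X_t$.

	\begin{claim}
		We have $\dim Z = 4$.
	\end{claim}
	\begin{proof}[Proof of claim]
		For $v \in A$, let $T_v := \{t \in T : v \in X_t\}$. If $\dim Z < 4$, then $T_v \cap T_w$ has positive dimension for all $t$ and all $v, w \in X_t$. Fix $t$, and fix $v \in X_t$ which does not lie on every curve of the family. Then $T_v$ has dimension at most one. So one of its finitely many one-dimensional components $T'$ is contained in $T_w$ for infinitely many $w \in X_t$. It follows that $X_{t'} = X_t$ for all $t' \in T'$, which is impossible.
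	\end{proof}

	\begin{claim}
		There are integers $a > b > 0$ such that the map $Z \to A$ given by $(v, w) \mapsto av - bw$ is generically finite.
	\end{claim}
	\begin{proof}[Proof of claim]
		For $a, b \in \BC$, let $\ell_{a,b} : \Lie(A)^2 \to \Lie(A)$ be given by the same formula. At a smooth point of $Z$, the determinant of $\ell_{a,b}$ on the tangent space of $Z$ is a polynomial in $(a, b)$. It suffices to show that, at some smooth point, this polynomial does not vanish at $(1, \sqrt{2})$.

		Otherwise, a local lift of $Z$ to $\Lie(A)^2$ contains a connected submanifold $L$ of positive dimension on which $\ell_{1, \sqrt{2}}$ is constant. Apply Theorem~\ref{thm-as} to $L$, regarded as a subset of a fiber of $\mc{X}^2 \to \mathfrak{H}_4$. The variety $Y$ in that theorem is a coset of a nonzero abelian subvariety of $A^2$. If $Y = A^2$, we get $8 \le 4 + 4 - \dim L$, which is false. If not, then the Lie algebra of the abelian subvariety is $\ker \ell_{a', b'}$ for integers $a', b'$ not both zero. This meets $\ker \ell_{1, \sqrt{2}}$ only in $0$, so $L$ is a point, which is also false.
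	\end{proof}

	Fix such $a$ and $b$. Torsion points are dense in $A$, so the pairs $(v, w) \in \bigcup_t X_t \times X_t$ with $av - bw$ torsion are dense in $Z$. Suppose that all these pairs are torsion points of $A^2$. By Raynaud's theorem~\cite{raynaud}, $Z$ is then a coset of a $4$-dimensional abelian subvariety. So $a'v - b'w$ is constant on $Z$ for some integers $a', b'$ not both zero. This is impossible, because $Z$ contains $X_t \times X_t$.

	We can therefore choose $v = \alpha_t(p)$ and $w = \alpha_t(q)$, not both torsion, with $av - bw$ torsion. Choose $x \in A$ with $bx = v$. Then $w - ax$ is torsion, and $x$ is not torsion. The divisor $a(p - \iota p) - b(q - \iota q)$ is torsion in the Jacobian of $\wt{C}_t$. Pushing it forward along $\alpha_t$ gives
	\[
		a([v] - [-v]) - b([w] - [-w]) = 0 \quad \text{in } \CH_0(A).
	\]
	Put $\gamma := \gamma(x)$. By~\ref{fourier}, we have $[\pm v] = \exp(\pm b\gamma)$ and $[\pm w] = \exp(\pm a\gamma)$. The relation becomes
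	\[
		0 = 2a \sinh(b\gamma) - 2b \sinh(a\gamma) = \gamma^{*3} * \Big( \frac{ab(b^2 - a^2)}{3}\,[0] + \text{a nilpotent element} \Big).
	\]
	The second factor is invertible. Hence $\gamma^{*3} = 0$, that is, $x \in V_3(A)$.
\end{proof}

\end{document}
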